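\documentclass{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\hdim}{\dim_{\mathrm H}}

\begin{document}

\title{On Hall's ray for inhomogeneous minima of binary quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1901 Minkowski showed that the inhomogeneous minimum
$$M(f)=\sup_{z\in\R^2}\inf_{v\in\Z^2}|f(v+z)|$$
of a real binary quadratic form of discriminant $1$ is at most $1/4$. We prove that the set of these minima, the inhomogeneous Markov spectrum, has a Hall's ray ending at Minkowski's constant. More precisely, it contains
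$$\left[\frac18,\frac17\right]\cup\left[\frac3{13},\frac14\right].$$
We prove the same for the largest inhomogeneous approximation constants of irrational numbers, and show that the normalised Euclidean minima of real quadratic fields are dense in both intervals. The proofs are constructive.
\end{abstract}

\maketitle

\section{Introduction and main results}

In 1901, Minkowski \cite{Min} obtained his theorem on the product of two inhomogeneous linear forms. To state it, take a real form $f(x,y)=ax^2+bxy+cy^2$ with $\Delta(f):=\sqrt{b^2-4ac}>0$, and define its \emph{inhomogeneous minimum} by
$$M(f):=\sup_{z\in\R^2}\ \inf_{v\in\Z^2}|f(v+z)|.$$
The theorem says that $M(f)\le\Delta(f)/4$, and equality holds for $f=xy$. Following \cite{Sha}, we call the set $\mathcal S$ of all values of $M(f)/\Delta(f)$ the \emph{inhomogeneous Markov spectrum}.

Davenport \cite{Dav} discovered that $\inf\mathcal S\geq1/128$. Ennola \cite{Enn} raised this bound to $1/30.69\ldots$, and an example of Pitman \cite{Pit} gives the value $1/12.92\ldots$. Many individual minima were computed by Barnes and Swinnerton-Dyer \cite{BSD}.

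The corresponding invariant of an irrational number $\alpha$ is
$$\rho(\alpha):=\sup_{\gamma\notin\Z+\alpha\Z}M(\alpha,\gamma),\qquad\text{where}\quad M(\alpha,\gamma):=\liminf_{|q|\to\infty}|q|\,\|q\alpha-\gamma\|,$$
and we write $\mathcal R$ for the set of its values. Again $\rho(\alpha)\le1/4$, and Grace \cite{Gra} found numbers with $\rho(\alpha)=1/4$. Bounds for $\rho(\alpha)$ in terms of the partial quotients of $\alpha$ were given by Pinner \cite{Pin} and by Paudel and Pinner \cite{PP}.

By the work of Hall \cite{Hal}, the homogeneous Markov and Lagrange spectra contain an interval, known as Hall's ray. Inhomogeneous versions are known when the shift is allowed to vary. Barnes \cite{Bar56} showed that $M(\alpha,\gamma)$ takes every value in $[0,1/4]$. For a fixed $\alpha$ and a varying $\gamma$, intervals of values were obtained by Pinner and Wolczuk \cite{PW} and by Crisp, Moran and Pollington \cite{CMP}. These results do not apply to $\mathcal S$ and $\mathcal R$, where the shift has to be the worst one. To our knowledge, neither set was known even to have positive measure. The direct analogue of Hall's theorem has thus remained open, although we have not seen it recorded as a formal conjecture.

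\begin{problem}\label{prob:main}
Do the spectra $\mathcal S$ and $\mathcal R$ contain an interval?
\end{problem}

We answer this question positively for both spectra. Put
$$I:=\left[\frac18,\frac17\right]\cup\left[\frac3{13},\frac14\right].$$

\begin{theorem}\label{thm:markov}
We have $\mathcal S\supseteq I$. Moreover, for every $\lambda\in I\setminus\{1/4\}$ there is a form $f$ which does not represent zero and satisfies $M(f)=\lambda\Delta(f)$.
\end{theorem}

The largest homogeneous minima form Markov's discrete chain. In contrast, Theorem \ref{thm:markov} shows that the largest inhomogeneous minima fill an interval. The same happens for irrational numbers, and there each value is taken on a large set.

\begin{theorem}\label{thm:lagrange}
We have $\mathcal R\supseteq I$. Moreover, for every $\lambda\in I\setminus\{1/4\}$,
$$\hdim\{\alpha\in\R\setminus\Q:\rho(\alpha)=\lambda\}>\frac12.$$
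\end{theorem}

Our last result concerns real quadratic fields $F$. Let $d_F$ be the discriminant of $F$, and let
$$M(F):=\sup_{z\in F}\ \inf_{v\in\mathcal O_F}|N_{F/\Q}(z-v)|$$
be its Euclidean minimum; see \cite{Lem} for a survey.

\begin{theorem}\label{thm:fields}
For every $\lambda\in I$ there are distinct real quadratic fields $F_1,F_2,\ldots$ such that
$$\lim_{j\to\infty}\frac{M(F_j)}{\sqrt{d_{F_j}}}=\lambda.$$
\end{theorem}

Values close to $1/4$ require all nearest integer partial quotients to be large (compare \cite{Fuk}). The Cantor sets defined by such a condition are too thin for Hall's method. Instead we choose the partial quotients of two continued fractions in turn. This technique is due to Shulga \cite{Shu}, who used it for sums of regular continued fractions, and later combined it with a concatenation of finite words to determine the Dirichlet spectrum for the $L_1$ norm \cite{Shu2}. In order to identify the worst shift we need all partial quotients to be even, and we compensate for this restriction by allowing both signs.

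Section \ref{sec:prelim} relates inhomogeneous minima to even continued fractions. Section \ref{sec:construction} contains the algorithm and the finite words which it produces. Theorems \ref{thm:markov} and \ref{thm:lagrange} are proved in Section \ref{sec:proofs}, and Theorem \ref{thm:fields} in Section \ref{sec:fields}. We close in Section \ref{sec:remarks} with an example and some questions.

\section{Preliminaries}\label{sec:prelim}

A word is called \emph{admissible} if its letters are non-zero even integers and no two adjacent letters both have absolute value $2$. For a finite admissible word we put
$$\langle k_1,k_2,\ldots,k_j\rangle:=\frac1{k_1-\langle k_2,\ldots,k_j\rangle},$$
where the empty word has value $0$. By induction on $j$,
\begin{equation}\label{eq:size}
|\langle k_1,\ldots,k_j\rangle|\le\frac35,\qquad\text{and}\qquad |\langle k_1,\ldots,k_j\rangle|\le\frac3{10}\quad\text{if }|k_1|\ge4.
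\end{equation}
The identity
\begin{equation}\label{eq:difference}
\frac1{k-x}-\frac1{k-x'}=\frac{x-x'}{(k-x)(k-x')}
\end{equation}
shows that the values of two admissible words with the same first $j$ letters differ by at most $2(3/5)^{2j}$. Hence an infinite admissible word also has a value, and the same bounds hold for it. This value is irrational, since otherwise the successive tails would be non-zero rationals with strictly decreasing denominators.

Let $(k_n)_{n\in\Z}$ be an admissible sequence. By the \emph{cut} $n$ we mean the place between $k_n$ and $k_{n+1}$. We attach to it the numbers
$$\xi_n=\langle k_n,k_{n-1},\ldots\rangle,\qquad \eta_n=\langle k_{n+1},k_{n+2},\ldots\rangle$$
and the form
$$f_n(x,y)=\frac{(x-\xi_ny)(y-\eta_nx)}{1-\xi_n\eta_n}.$$
This form has $\Delta(f_n)=1$ and does not represent zero. For $(x',y')=(y,\,k_{n+1}y-x)$ we have
\begin{equation}\label{eq:shift}
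x'-\xi_{n+1}y'=\xi_{n+1}(x-\xi_ny),\qquad y-\eta_nx=\eta_n(y'-\eta_{n+1}x'),
\end{equation}
and also
\begin{equation}\label{eq:denominator}
\frac{1-\xi_n\eta_n}{\eta_n}=k_{n+1}-\xi_n-\eta_{n+1}=\frac{1-\xi_{n+1}\eta_{n+1}}{\xi_{n+1}}.
\end{equation}
Therefore $f_{n+1}(x',y')=f_n(x,y)$, so all the forms $f_n$ are equivalent under $\mathrm{SL}_2(\Z)$.

Write $\varphi(x)=x/(1-x)$ and
$$J_n^{\pm}:=\varphi(\pm\xi_n)+\varphi(\pm\eta_n),\qquad J_n:=\max(J_n^+,J_n^-).$$
A direct computation gives
\begin{equation}\label{eq:values}
|f_n(1,\pm1)|=\frac{(1\mp\xi_n)(1\mp\eta_n)}{1-\xi_n\eta_n}=\frac1{1+J_n^\pm}.
\end{equation}
The function $\varphi$ increases on $(-1,1)$, while $|\xi_n|\le1/(|k_n|-1)$ and $|\eta_n|\le1/(|k_{n+1}|-1)$. Thus, whenever the letter involved is not $\pm2$,
\begin{equation}\label{eq:crude}
\varphi(\pm\xi_n)\le\frac1{|k_n|-2},\qquad \varphi(\pm\eta_n)\le\frac1{|k_{n+1}|-2}.
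\end{equation}

We need a lower and an upper bound for $M(f_0)$. Both are essentially classical, and we include short proofs of the versions which we use. The first one concerns the shift $(1/2,1/2)$; compare \cite{BSD,Gra,Pin}.

\begin{lemma}\label{lem:lower}
Let $s>0$ and assume that $J_n\le s$ for all $n\in\Z$. Then
$$\left|f_0\left(q+\frac12,\,p+\frac12\right)\right|\ge\frac1{4(1+s)}\qquad\text{for all }p,q\in\Z.$$
\end{lemma}

\begin{proof}
We have to show that $|f_0(x,y)|\ge1/(1+s)$ for odd integers $x,y$. Define $(u_n)_{n\in\Z}$ by $(u_{-1},u_0)=(x,y)$ and $u_{n+1}=k_{n+1}u_n-u_{n-1}$. All $u_n$ are odd, and $f_0(x,y)=f_n(u_{n-1},u_n)$ for every $n$. If two consecutive terms have absolute value $1$, the claim follows from \eqref{eq:values}.

Otherwise, choose $n$ for which $|u_n|$ is minimal, and put
$$X=\frac{u_{n-1}}{u_n}-\xi_n,\qquad Y=\frac{u_{n+1}}{u_n}-\eta_{n+1}.$$
By \eqref{eq:shift} and \eqref{eq:denominator} we have $f_0(x,y)=u_n^2XY/(X+Y)$, whence
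$$|f_0(x,y)|\ge\frac{u_n^2}2\min(|X|,|Y|).$$
If $|u_n|\ge3$, then $|X|,|Y|\ge2/5$ by \eqref{eq:size}. If $|u_n|=1$, then $|u_{n\pm1}|\ge3$ and $|X|,|Y|\ge12/5$. In both cases $|f_0(x,y)|>1$.
\end{proof}

The upper bound is a local version of a theorem of Barnes \cite{Bar50}.

\begin{lemma}\label{lem:upper}
Let $f$ be a real binary quadratic form and let $\mu>0$. Assume that $f(1,0)$, $f(0,1)$, $f(1,1)$ lie in $[-\mu,\mu]$, and are neither all positive nor all negative. Then every translate of $\Z^2$ has a point $w\in[-1,1]^2$ with $|f(w)|\le\mu/4$.
\end{lemma}

\begin{proof}
Write the translate as $z+\Z^2$ with $z\in[0,1]^2$. The point $z$ lies in a lattice triangle with sides $\pm(1,0)$, $\pm(0,1)$, $\pm(1,1)$. After replacing $f$ by $\pm f/\mu$, we can label its vertices so that
$$f(V_1-V_0)=a,\qquad f(V_2-V_0)=b,\qquad f(V_1-V_2)=-c,\qquad a,b,c\in[0,1].$$
Let $z=rV_0+pV_1+qV_2$, where $p,q,r\ge0$ and $p+q+r=1$. The numbers $g_i=f(z-V_i)$ are
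\begin{align*}
g_0&=(p+q)(pa+qb)+pqc,\\
g_1&=r(1-p)a-rqb-(1-p)qc,\\
g_2&=r(1-q)b-rpa-(1-q)pc.
\end{align*}
Suppose that $|g_i|>1/4$ for all $i$. Then $g_0>1/4$, and in particular $p+q>0$. Since
$$rg_0+(1-r)g_1=r(1-r)a-q^2c\le\frac14,$$
we must have $g_1<-1/4$. By symmetry $g_2<-1/4$. It follows that
$$\frac{p+q}4<-pg_1-qg_2=pq(1+r)c-r^2(pa+qb)\le\frac{(p+q)(1-r)(1+r)}4\le\frac{p+q}4.$$
This is a contradiction, so one of the points $w=z-V_i$ has the required property.
\end{proof}

\section{The main construction}\label{sec:construction}

To make the two bounds meet at the value $1/(4(1+s))$, we have to solve the equation $J_0^+=s$ while keeping $J_n\le s$ at every cut. We begin with the equation.

For an even $K\ge4$, let $E(K)$ be the set of values of all finite or infinite words with even letters of absolute value at least $K$. The empty word is allowed. Every $x\in E(K)$ satisfies $|x|\le1/(K-1)$. The next lemma is a version of the algorithm from \cite{Shu} for even partial quotients of both signs.

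\begin{lemma}\label{lem:algorithm}
Let $K\ge4$ be even and let $d>0$ satisfy $d^2K<1$. Assume that
\begin{equation}\label{eq:invariant}
AB+CD=1,\qquad |B|,|C|,|D|\le d.
\end{equation}
Then the function $\Phi(\xi,\eta)=D-A\xi-B\eta-C\xi\eta$ has a zero in $E(K)\times E(K)$.
\end{lemma}

\begin{proof}
If $D=0$, take $\xi=\eta=0$. Otherwise let $k$ be an even integer nearest to $A/D$. From \eqref{eq:invariant} we get $|A|\ge(1-d^2)/d$, so
$$|k|\ge\frac{|A|}{|D|}-1\ge\frac1{d^2}-2>K-2.$$
As $k$ is even, $|k|\ge K$. Put
$$(A',B',C',D')=(kB+C,\ D,\ -B,\ kD-A).$$
We have $A'B'+C'D'=AB+CD$, and $|D'|\le|D|$ by the choice of $k$. Hence the new quadruple also satisfies \eqref{eq:invariant}. The corresponding function $\Phi'$ is related to $\Phi$ by
\begin{equation}\label{eq:step}
\Phi\left(\frac1{k-\xi'},\,\eta\right)=\frac{\Phi'(\eta,\xi')}{k-\xi'}.
\end{equation}
Observe that the two unknowns have exchanged their places.

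We repeat this step, and stop only if the last entry of the quadruple vanishes. Denote the successive values of $k$ by $a_1,b_1,a_2,b_2,\ldots$. Let $\xi^{(j)}=\langle a_1,a_2,\ldots\rangle$ and $\eta^{(j)}=\langle b_1,b_2,\ldots\rangle$ be formed from the letters found in the first $j$ steps, and let $D^{(j)}$ be the last entry of the quadruple after these steps. Applying \eqref{eq:step} $j$ times, we get
$$|\Phi(\xi^{(j)},\eta^{(j)})|\le\frac{|D^{(j)}|}{(K-1)^j}\le\frac d{(K-1)^j}.$$
If the process stops after $j$ steps, then $(\xi^{(j)},\eta^{(j)})$ is a zero of $\Phi$. If it does not stop, the limit of these pairs is a zero.
\end{proof}

We apply the lemma as follows. For a real $\sigma$ and odd integers $m,\ell$, put
\begin{equation}\label{eq:quadruple}
A=\ell\sigma-1,\qquad B=m\sigma-1,\qquad C=-\sigma,\qquad D=\ell B-m.
\end{equation}
Then $AB+CD=1$, and for $|\xi|,|\eta|<1$ the equation $\Phi(\xi,\eta)=0$ is equivalent to
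\begin{equation}\label{eq:sum}
\frac1{m-\xi}+\frac1{\ell-\eta}=\sigma.
\end{equation}

Let $0<s_1<s_2$. A finite admissible word $W$ with a marked inner cut is called an \emph{$(s_1,s_2)$-block} if the following three properties hold for every occurrence of $W$ in every admissible sequence.
\begin{enumerate}
\item[(B1)] The first and the last letter of $W$ have absolute value at least $2+2/s_2$.
\item[(B2)] At each cut $n$ between two letters of $W$ one has $J_n\le s_2$.
\item[(B3)] At the marked cut $n$ one has $\xi_n>0$, and $|f_n(1,0)|$, $|f_n(0,1)|$, $|f_n(1,1)|$ are at most $1/(1+s_1)$.
\end{enumerate}
The condition $\xi_n>0$ gives $f_n(0,1)<0<f_n(1,1)$. So at the marked cut Lemma \ref{lem:upper} applies to $f_n$ with $\mu=1/(1+s_1)$.

\begin{proposition}\label{prop:blocks}
If the interval $(s_1,s_2)$ meets $\left(0,\frac1{12}\right)\cup\left(\frac{11}{15},1\right)$, then an $(s_1,s_2)$-block exists.
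\end{proposition}

\begin{proof}
Fix an irrational $s$ in the intersection. We first build a word, which may be finite or infinite on either side, and reduce it to a block at the end. For a word with a finite side, the quantities of Section \ref{sec:prelim} are defined by the same formulas with finite continued fractions.

\smallskip
\emph{Case 1: $0<s<1/12$.} Let $K$ be the least even integer with $K\ge2+2/s$, and let $d=9s/4$. Then $K\ge26$, $d<3/16$ and
$$d^2K<\frac{81}{16}s^2\left(\frac2s+4\right)=\frac{81}8s(1+2s)<\frac{63}{64}.$$
We use \eqref{eq:quadruple} with $\sigma=s$. Choose the odd integer $m$ so that
$$-\frac{5s}9<B\le\frac{13s}9.$$
Then $m>1/s-5/9$, so $m\ge13$. Also $B\ne0$, because $s$ is irrational. Next choose the odd integer $\ell$ so that
$$\theta:=\frac{m+s}B-\ell\in\left[\frac14,\frac94\right).$$
We have $D=s-\theta B$ and $-5s/4<\theta B<13s/4$. Thus $|B|,|C|,|D|\le d$, and Lemma \ref{lem:algorithm} gives a solution $\xi=\langle a_1,a_2,\ldots\rangle$, $\eta=\langle b_1,b_2,\ldots\rangle$ of \eqref{eq:sum} with $\xi,\eta\in E(K)$. Consider the word
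$$\ldots,a_2,\ a_1,\ m+1\ \big|\ \ell+1,\ b_1,\ b_2,\ldots,$$
in which the bar is the cut $0$. The integer $\ell=(m+D)/B$ has the sign of $B$, and $|\ell|>8/s$. Hence $|\ell+1|\ge K$. By \eqref{eq:crude}, we get $J_n\le2/(K-2)\le s$ at all cuts other than $-1$ and $0$.

Since $\xi_0$ and $\eta_{-1}$ are positive, \eqref{eq:crude} also gives $J_0^-,J_{-1}^-\le1/(K-2)<s$. The two remaining quantities are
$$J_0^+=\frac1{m-\xi}+\varphi(\eta_0),\qquad J_{-1}^+=\varphi(\xi)+\frac1{m-\eta_0}.$$
Here $\varphi(\eta_0)=1/(\ell-\eta)$, so $J_0^+=s$ by \eqref{eq:sum}. The function $u\mapsto\varphi(u)-1/(m-u)$ increases on $(-1,1)$. Therefore $J_{-1}^+\le s$ will follow once we show that $\xi\le\eta_0$.

Put $N=\ell-\eta$, so that $\eta_0=1/(N+1)$. The equation $\Phi(\xi,\eta)=0$ reads $\xi(sN-1)=D-B\eta$, while $\eta_0(sN-1)=s-(1+s)\eta_0$. Subtracting and dividing by $B$, we obtain
\begin{equation}\label{eq:comparison}
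(\eta_0-\xi)\,\frac{sN-1}B=\theta+\eta-\frac{1+s}{B(N+1)}.
\end{equation}
The factor $(sN-1)/B$ is positive, since $N$ has the sign of $B$ and $s|N|>1$. Moreover,
$$B(N+1)=m+D+B(1-\eta)\ge13-3d>12.$$
So the right-hand side of \eqref{eq:comparison} exceeds $\frac14-\frac1{25}-\frac1{11}>0$, and indeed $\xi<\eta_0$.

Finally, $f_0(1,1)=1/(1+s)$ by \eqref{eq:values}, whereas $|f_0(1,0)|$ and $|f_0(0,1)|$ are less than $1/3$ by \eqref{eq:size}.

\smallskip
\emph{Case 2: $11/15<s<1$.} Now take $K=8$, $d=1/3$ and $\sigma=s-1\in(-4/15,0)$. If $|\sigma|<1/4$, let $m$ be the odd integer nearest to $1/\sigma$. Otherwise let $m=-5$. In both situations $m\le-5$ and $0<|B|<1/3$. Let $\ell$ be an odd integer nearest to $m/B$. Then $|D|\le|B|$ and $|\ell|\ge14$. Lemma \ref{lem:algorithm} gives $\xi=\langle a_1,a_2,\ldots\rangle$ and $\eta=\langle b_1,b_2,\ldots\rangle$ in $E(8)$ such that
$$x+y=\sigma,\qquad\text{where}\quad x=\frac1{m-\xi}\in\left(-\frac14,0\right),\quad y=\frac1{\ell-\eta}\in\left(-\frac1{13},\frac1{13}\right).$$
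This time we consider the admissible word
$$\ldots,a_2,\ a_1,\ m+1,\ 2\ \big|\ \ell+1,\ b_1,\ b_2,\ldots.$$
By \eqref{eq:crude}, we have $J_n\le\frac16+\frac12<s$ at all cuts other than $-1$ and $0$. As before, $\xi_0$ and $\eta_{-1}$ are positive, so $J_0^-,J_{-1}^-\le1/2$. The identity $\varphi(1/(2-u))=1+\varphi(u)$ gives
$$\varphi(\xi_{-1})=x,\qquad\varphi(\xi_0)=1+x,\qquad\varphi(\eta_0)=y,\qquad\varphi(\eta_{-1})=1+y.$$
Hence $J_{-1}^+=J_0^+=s$ and $f_0(1,1)=1/(1+s)$. Furthermore,
$$\frac{|f_0(1,0)|}{f_0(1,1)}=|y|(2+x)<1,\qquad \frac{|f_0(0,1)|}{f_0(1,1)}=(1+x)(1+y)\le\left(1+\frac\sigma2\right)^2<1.$$

\smallskip
\emph{Passing to a block.} In both cases we mark the cut $0$ and treat each of the expansions $(a_i)$ and $(b_i)$ as follows. If it is infinite, we truncate it at a distant place. If it is finite, we append one large even letter. The resulting finite word $W$ satisfies (B1), because $K\ge2+2/s$.

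Extend $W$ to an admissible sequence in any way. At the cuts of $W$ other than $-1$ and $0$ the bound $J_n\le s$ still holds, since it used only \eqref{eq:crude}. The numbers $\xi_{-1},\eta_{-1},\xi_0,\eta_0$ are as close as we wish to those considered above, uniformly in the extension, provided that the truncation is distant enough and the appended letters are large enough. As $s_1<s<s_2$, properties (B2) and (B3) follow by continuity.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

The value $1/4$ lies in $\mathcal S$ because $M(xy)=1/4$, and it lies in $\mathcal R$ by \cite{Gra}. So let $\lambda\in I\setminus\{1/4\}$, and write
$$\lambda=\frac1{4(1+s)},\qquad s\in\left(0,\frac1{12}\right]\cup\left[\frac34,1\right].$$
Take positive numbers $s_j<s$ tending to $s$. By Proposition \ref{prop:blocks}, there is an $(s_j,s)$-block $W_j$ for each $j$. Fix an even $K\ge2+2/s$. Let $U_1,U_2,\ldots$ be arbitrary finite words whose letters are even and at least $K$, and define
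\begin{equation}\label{eq:sequence}
k_n=K\quad(n\le0),\qquad (k_1,k_2,\ldots)=U_1W_1U_2W_2\ldots.
\end{equation}
This sequence is admissible, and $J_n\le s$ for all $n$. Indeed, inside the blocks this is (B2), and at the other cuts it follows from (B1) and \eqref{eq:crude}. Let $n_j$ be the position of the marked cut of $W_j$.

\begin{proof}[Proof of Theorem \ref{thm:markov}]
Lemma \ref{lem:lower} gives $M(f_0)\ge\lambda$. On the other hand, (B3) and Lemma \ref{lem:upper} give
$$M(f_0)=M(f_{n_j})\le\frac1{4(1+s_j)}$$
for every $j$. Hence $M(f_0)=\lambda$. The form $f_0$ has $\Delta(f_0)=1$ and does not represent zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lagrange}]
We first show that the irrational number $\alpha=\eta_0$ satisfies $\rho(\alpha)=\lambda$. Write $f_0$ as
\begin{equation}\label{eq:linear}
f_0(x,y)=(y-\alpha x)\left(x-\frac{\xi_0(y-\alpha x)}{1-\xi_0\alpha}\right).
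\end{equation}
Let $\gamma_0=(1-\alpha)/2$, which is not in $\Z+\alpha\Z$. For $(x,y)=(q+\frac12,p+\frac12)$ we have $y-\alpha x=p+\gamma_0-q\alpha$. Take for $p$ the integer nearest to $q\alpha-\gamma_0$. Then Lemma \ref{lem:lower} and \eqref{eq:linear} give
$$\lambda\le\|q\alpha-\gamma_0\|\,(|q|+O(1)).$$
Thus $\rho(\alpha)\ge M(\alpha,\gamma_0)\ge\lambda$.

Now take any $\gamma\notin\Z+\alpha\Z$. The unimodular change of variables leading from $f_0$ to $f_{n_j}$ carries $\Z^2+(0,\gamma)$ to a translate of $\Z^2$. By Lemma \ref{lem:upper}, there are integers $p_j,q_j$ such that
$$|f_0(q_j,p_j+\gamma)|\le\frac1{4(1+s_j)}$$
and the image of $(q_j,p_j+\gamma)$ lies in $[-1,1]^2$. By \eqref{eq:shift} and \eqref{eq:size},
$$0<|p_j+\gamma-q_j\alpha|\le2\,|\eta_0\eta_1\cdots\eta_{n_j-1}|\to0.$$
This forces $|q_j|\to\infty$, and \eqref{eq:linear} yields $M(\alpha,\gamma)\le\lambda$. So $\rho(\alpha)=\lambda$ for every choice of the words $U_j$.

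It remains to estimate the dimension. Choose an even $L$ so large that the sum of $(k+1)^{-1}$ over $k\in\{K,K+2,\ldots,L\}$ exceeds $1$. Then there is $\delta>1/2$ for which the sum of $(k+1)^{-2\delta}$ over the same set equals $1$. Fix the lengths of the words $U_j$, growing so fast that the sum of $\log(|k_i|+1)$ over the positions $1\le i\le n$ lying in the blocks is $o(n)$. Choose the letters of the $U_j$ independently from $\{K,K+2,\ldots,L\}$, taking $k$ with probability $(k+1)^{-2\delta}$. Let $\nu$ be the resulting distribution of $\alpha$. It has no atoms.

Suppose that two sequences \eqref{eq:sequence}, with values $\alpha$ and $\alpha'$, first differ at the position $n+1$. Let $P$ be the probability of their common beginning $k_1,\ldots,k_n$. By \eqref{eq:size} we have $|1/\eta_n-1/\eta_n'|\ge2-6/5$, and so \eqref{eq:difference} gives
$$|\alpha-\alpha'|\ge\frac4{5(L+1)^2}\prod_{i=1}^n(|k_i|+1)^{-2}=e^{-o(n)}P^{1/\delta}.$$
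Only $o(n)$ of the first $n$ positions lie in the blocks, so $P$ is exponentially small in $n$. Hence for each $\delta'\in(0,\delta)$ there is a constant $c$ with $P\le c\,|\alpha-\alpha'|^{\delta'}$. Given an interval $V$ of positive $\nu$-measure, apply this to the longest common beginning of all our sequences with values in $V$. We get $\nu(V)\le c\,|V|^{\delta'}$. By the mass distribution principle, the set $\{\alpha:\rho(\alpha)=\lambda\}$ has Hausdorff dimension at least $\delta$.
\end{proof}

\section{Real quadratic fields}\label{sec:fields}

To obtain norm forms we insert a block into a symmetric period. For regular continued fractions, fields with a prescribed symmetric part of the period were constructed by Friesen \cite{Fri}, and we follow the same plan.

\begin{proof}[Proof of Theorem \ref{thm:fields}]
Let $W$ be an $(s_1,s_2)$-block. In view of Proposition \ref{prop:blocks}, it suffices to find infinitely many real quadratic fields $F$ with
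\begin{equation}\label{eq:goal}
\frac1{4(1+s_2)}\le\frac{M(F)}{\sqrt{d_F}}\le\frac1{4(1+s_1)}.
\end{equation}
Let $(k_1,\ldots,k_r)$ consist of $W$, one even letter which is at least $2+2/s_2$, and $W$ written backwards. This is a palindrome of odd length. For an even $N$ with $|N|\ge2+2/s_2$, consider the admissible sequence with period $(k_1,\ldots,k_r,N)$. Properties (B1) and (B2) are preserved by reversal, so $J_n\le s_2$ for all $n$. By Lemmas \ref{lem:lower} and \ref{lem:upper},
\begin{equation}\label{eq:periodic}
\frac1{4(1+s_2)}\le\inf_{p,q\in\Z}\left|f_0\left(q+\frac12,p+\frac12\right)\right|\le M(f_0)\le\frac1{4(1+s_1)}.
\end{equation}

By symmetry $\xi_0=1/(N-\eta_0)$. Hence $f_0$ is proportional to
$$y^2-Nxy+hx^2,\qquad h=\eta_0(N-\eta_0).$$
The map $x\mapsto1/(k-x)$ has the matrix $G_k=\left(\begin{smallmatrix}0&1\\-1&k\end{smallmatrix}\right)$, whose transpose equals its conjugate by $\operatorname{diag}(1,-1)$. The product along a palindrome has the same property, so
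$$G_{k_1}\cdots G_{k_r}=\begin{pmatrix}-u&v\\-v&w\end{pmatrix},\qquad v^2-uw=1.$$
Since $r$ is odd, reduction modulo $2$ shows that $u$ and $w$ are even. Also $w\ne0$, because $\langle k_1,\ldots,k_r\rangle$ is finite. The relation $\eta_0=(v-u\xi_0)/(w-v\xi_0)$ is equivalent to $wh=vN-u$.

Take $N=uv+wt$, where $t$ is a large positive integer. Then $N$ is even and $h=u^2+vt$. So $f_0$ is proportional to
\begin{equation}\label{eq:norm}
\left(y-\frac N2x\right)^2-Q(t)x^2,\qquad Q(t)=\frac{(uv+wt)^2}4-u^2-vt.
\end{equation}
The quadratic polynomial $Q$ has integer coefficients, a positive leading coefficient, and discriminant $v^2(1-uw)+u^2w^2=1$. Therefore
$$Q(t)=(\alpha_1t+\beta_1)(\alpha_2t+\beta_2),\qquad \alpha_i,\beta_i\in\Z,\quad \alpha_1\beta_2-\alpha_2\beta_1=\pm1.$$
One of $\alpha_1,\alpha_2$ is odd, so $Q$ takes an even value. The middle coefficient of $Q$ is odd, so $Q(t+2)\equiv Q(t)+2\pmod4$. Thus $Q(t)\equiv2\pmod4$ for all $t$ in some residue class modulo $4$.

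Consider the integers $1\le t\le T$ in this class with $Q(t)\neq0$. The two linear factors take coprime values. So if $p^2$ divides $Q(t)$ for an odd prime $p$, then $p=O(\sqrt T)$ and $t$ lies in one of at most two classes modulo $p^2$. The proportion of such $t$ is at most
$$2\sum_{p\ge3}p^{-2}+O(T^{-1/2}),$$
which stays below a constant less than $1$ for large $T$. Hence $Q(t)$ is square-free and congruent to $2$ modulo $4$ for infinitely many $t$.

For each large such $t$, the field $F=\Q(\sqrt{Q(t)})$ has $\mathcal O_F=\Z[\sqrt{Q(t)}]$ and $d_F=4Q(t)$. The form \eqref{eq:norm} is its norm form in an integral basis, and it equals $\pm\sqrt{d_F}\,f_0$. The shift $(1/2,1/2)$ corresponds to an element of $F$, so \eqref{eq:periodic} implies \eqref{eq:goal}.
\end{proof}

\section{An example, final remarks and open problems}\label{sec:remarks}

The steps in Case 1 of Proposition \ref{prop:blocks} can also be carried out for a rational $s$, as long as $B\ne0$. Take $\lambda=83/356$, that is $s=6/83$. Then $m=15$ and $\ell=177$. In Lemma \ref{lem:algorithm}, the successive values of $83D$ are $-6,5,4,3,2,1,0$, and we arrive at the word
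$$1150,\ 344,\ -164,\ 16\ \big|\ 178,\ -230,\ 576,\ 3446.$$
It encodes the identity
$$\frac6{83}=\frac1{15-\langle-164,344,1150\rangle}+\frac1{177-\langle-230,576,3446\rangle}.$$

Theorem \ref{thm:markov} has a consequence for products of $n\ge3$ linear forms. Multiplying a product of linear forms by a new variable halves its inhomogeneous minimum. Hence the inhomogeneous Markov spectrum in dimension $n$, as defined in \cite{Sha}, contains $2^{2-n}I$.

We have not determined the whole of $\mathcal S$ or $\mathcal R$. The endpoints $1/8$, $1/7$ and $3/13$ were chosen to keep the estimates short, and we do not claim that they are optimal.

\begin{problem}
What is the infimum of the numbers $\lambda$ for which $[\lambda,1/4]\subseteq\mathcal S$? Is $\mathcal S$ an interval?
\end{problem}

Our algorithm bounds the partial quotients only from below, which leaves the following question.

\begin{problem}
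Is every $\lambda\in[3/13,1/4)$ equal to $\rho(\alpha)$ for some badly approximable $\alpha$?
\end{problem}

\end{document}
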